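\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Finitely generated amenable uniformly simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinite two-generated amenable groups which are
sixteen-uniformly simple. Their group algebras over all fields, and their group
$C^*$-algebras, have no nonzero proper ideal other than the augmentation ideal.
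They have only two extreme characters. The proofs combine the displacement
method with a passage to the limit in the space of marked groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

As in \cite{GG}, we say that a group is \textbf{$N$-uniformly simple} if, for
any two nontrivial elements $f$ and $g$, one can write $f$ with at most $N$
factors, each conjugate to $g$ or to $g^{-1}$. It is \textbf{uniformly simple}
if some $N$ works. Juschenko and Monod \cite{JM} found the first infinite
finitely generated simple amenable groups. This paper is concerned with the
problem of whether such a group can be uniformly simple, which to our knowledge
has been open. We show that it can.

\begin{theorem}\label{thm:main}
There are continuum many pairwise nonisomorphic infinite two-generated amenable
groups which are sixteen-uniformly simple and have commutator width at most
three.
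\end{theorem}

Examples were known once either amenability or finite generation is given up.
Gal and Gismatullin \cite{GG} proved that the simple Higman--Thompson groups
$G'_{q,r}$ are nine-uniformly simple. These groups are finitely generated, but
contain nonabelian free subgroups. Hall's universal group \cite{Hall} is
amenable and uniformly simple, but it is locally finite.

Our groups also provide finitely generated examples for a problem about group
rings. The \textbf{augmentation ideal} of a group algebra $K\Gamma$, or of the
full group $C^*$-algebra $C^*(\Gamma)$, is the kernel of the trivial
representation. Kaplansky asked when it is the only nonzero proper two-sided
ideal of $K\Gamma$. Bonvallet, Hartley, Passman, and Smith \cite{BHPS} proved
that this happens for algebraically closed groups and for Hall's group. The
question has since been studied mostly for locally finite groups, see
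\cite{Zal}. We know of no earlier infinite example which is finitely generated,
even a nonamenable one.

\begin{theorem}\label{thm:ideals}
The groups $\Gamma$ in Theorem \ref{thm:main} can be chosen so that the
augmentation ideal is the only nonzero proper two-sided ideal of $K\Gamma$, for
every field $K$, and the only nonzero proper closed two-sided ideal of
$C^*(\Gamma)$.
\end{theorem}

Hence $C^*(\Gamma)$ is just-infinite in the sense of Grigorchuk, Musat, and
R{\o}rdam \cite{GMR}. The groups with this property constructed by Belyaev,
Grigorchuk, and Shumyatsky \cite{BGS} are, again, locally finite.

By a \textbf{character} we mean a conjugation invariant positive definite
function $\tau$ with $\tau(1)=1$. Each group has the trivial character, which
is constant, and the regular character $\delta_1$. Dudko and Medynets \cite{DM}
showed that the groups $G'_{q,r}$ have no further extreme characters. Our third
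result gives finitely generated amenable groups with this property.

\begin{theorem}\label{thm:characters}
The groups $\Gamma$ in Theorems \ref{thm:main} and \ref{thm:ideals} can be
chosen so that, in addition, every character of\/ $\Gamma$ is a convex
combination of the trivial and the regular one. Consequently, every nontrivial
ergodic measure preserving action of\/ $\Gamma$ on a standard probability space
is essentially free.
\end{theorem}

We take the strategy for uniform simplicity from \cite{GG}, where it is built
on the work of Burago, Ivanov, and Polterovich \cite{BIP}. One multiplies $f$
by a few conjugates of $g^{\pm1}$, so that the result lies in a subgroup
displaced by a conjugate of $g$, and then one bounds its commutator length in
that subgroup. In \cite{GG} the displacement comes from a proximal action. This
is not available to us, as Proposition \ref{prop:obstruction} below shows.
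Therefore we use a different action for each finite set of elements, and these
are actions of groups which only approximate $\Gamma$.

The approximating groups $Q(Y)$ are elementary amenable and not simple. They
are defined in Section \ref{sec:displacement}, where the strategy is carried
out for elements of almost full support. Section \ref{sec:generation} contains
a generation criterion. The main step is made in Section \ref{sec:enlarge}: we
perturb $Q(Y)$ to another group of the same kind, keeping all short relations,
so that all short nontrivial elements acquire almost full support. Characters
and ideals are treated in Sections \ref{sec:characters} and \ref{sec:ideals}.
In Section \ref{sec:limit} we deduce that a generic limit of the groups $Q(Y)$
satisfies all three theorems. The theorem of Juschenko and Monod is not used.

Several other ingredients have known sources. The splicing of actions in
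Section \ref{sec:enlarge} is in the spirit of the composition of coset diagrams
due to Higman and Conder \cite{Conder}. The commutator \eqref{eq:marker} is the
one with which Matui \cite{Matui} proves finite generation of commutator
subgroups of topological full groups. Displacement was applied to characters in
\cite{DM}. The space of marked groups is due to Grigorchuk \cite{Gri}, and
Baire category arguments in it were developed by Champetier \cite{Cha}.

We end the introduction with the obstruction mentioned above.

\begin{proposition}\label{prop:obstruction}
Suppose that an amenable $N$-uniformly simple group with $k$ generators acts
nontrivially on a set. Then any family of nontrivial elements with pairwise
disjoint supports has at most $kN$ members.
\end{proposition}

\begin{proof}
Discard the global fixed points and take an invariant mean $m$ on the rest. The
supports of the generators cover this set, so $m(\supp f)\geq1/k$ for some
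generator $f$. The function $g\mapsto m(\supp g)$ is subadditive, symmetric,
and conjugation invariant. Thus $m(\supp g)\geq 1/(kN)$ for each $g\neq1$.
\end{proof}

In particular, the simple amenable groups of Juschenko and Monod and those of
Nekrashevych \cite{Nek} are not uniformly simple, and none of our groups is
isomorphic to any of them.

\section{Displacement in groups of almost periodic permutations}
\label{sec:displacement}

We write ${}^gh=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. An element $h$
\textbf{displaces} a subgroup $H$ if $H$ and ${}^hH$ commute elementwise.

\begin{lemma}[{\cite[Lemma 2.1]{GG}}]\label{lem:displace}
If $h$ displaces $H$, then each commutator of elements of $H$ is a product of
four conjugates of $h^{\pm1}$ by elements of $H$.
\end{lemma}

\begin{proof}
For $\alpha,\beta\in H$ one has $[\alpha,\beta]=[\alpha,[\beta,h]]=
{}^{\alpha\beta}h\cdot{}^{\alpha}h^{-1}\cdot h\cdot{}^{\beta}h^{-1}$.
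\end{proof}

The group of finitely supported even permutations of a set $U$ is denoted by
$\Alt(U)$. We shall often use that
\begin{equation}\label{eq:alt}
\langle\Alt(U),\Alt(V)\rangle=\Alt(U\cup V)
\quad\text{if }|U|,|V|\geq3\text{ and }U\cap V\neq\varnothing.
\end{equation}

Let $Y$ be a finite set. The subsets $\Z\times\{y\}$ and $\{n\}\times Y$ of
$\Z\times Y$ are called \textbf{rows} and \textbf{columns}, and we refer to
them by $y$ and $n$. A permutation of $\Z\times Y$ is \textbf{periodic} if it
commutes with the shift $t(n,y)=(n+1,y)$. The periodic permutations form the
group $\Z^Y\rtimes\Sym(Y)$, where $\Z^Y$ translates the rows and $\Sym(Y)$ acts
on the second coordinate. Let $\Z^Y_0$ consist of the vectors with sum zero,
and put
\[
P(Y)=\Z_0^Y\rtimes\Alt(Y),\qquad Q(Y)=\Alt(\Z\times Y)\rtimes P(Y).
\]
Both are groups of permutations of $\Z\times Y$. The group $Q(Y)$ is amenable,
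since it has a locally finite normal subgroup with virtually abelian quotient.
The group $P(Y)$ is the kernel of a homomorphism
$\Z^Y\rtimes\Sym(Y)\to\Z\times\{\pm1\}$, so it contains every periodic
permutation of odd order. For $A\subseteq Y$, the elements of $Q(Y)$ supported
in $\Z\times A$ form the group $Q(A)$.

\begin{lemma}\label{lem:two}
If $A\subset A'$ and $|A'|\geq|A|+3$, then every element of $Q(A)$ is a product
of two commutators in $Q(A')$.
\end{lemma}

\begin{proof}
We use the classical fact that an even permutation of $n$ points is a product
of two $n$-cycles (see \cite{Ber}). After adding at most one row to $A$, we may
assume that $|A|$ is odd and $|A'\smallsetminus A|\geq2$. Write the given
element as $\varphi v\sigma$ with $\varphi\in\Alt(\Z\times A)$, $v\in\Z_0^A$,
and $\sigma\in\Alt(A)$.

Let $\sigma=\gamma_1\gamma_2$, where $\gamma_1,\gamma_2\in\Alt(A)$ are
$|A|$-cycles. The image of $1-\gamma_1$ on $\Z^A$ is $\Z^A_0$, so $v\gamma_1$
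is conjugate to $\gamma_1$ by an element of $\Z^A$. Hence
$v\gamma_1={}^z\gamma_2^{-1}$ for some $z\in\Z^A\rtimes\Sym(A)$. Multiplying
$z$ by a periodic permutation of the rows in $A'\smallsetminus A$, we get
$z\in P(A')$. Now $v\sigma=[z,\gamma_2^{-1}]$. Likewise, $\varphi$ is a product
of two cycles of the same odd length. Any two such cycles are conjugate in
$\Alt(\Z\times A)$, so $\varphi$ is a commutator too.
\end{proof}

We say that $g\in Q(Y)$ \textbf{carries} a row $y$ if there is $y'\neq y$ such
that $g(n,y)=(n,y')$ for all $n\in\Z$. In this case we write $y'=gy$. We call
$g$ \textbf{$\eps$-free} if $|Y|\geq1/\eps$ and $g$ carries at least
$(1-\eps)|Y|$ rows. From now on we always assume that $0<\eps\leq1/200$.

\begin{lemma}\label{lem:decomposition}
Let $g\in Q(Y)$ be $\eps$-free. There is a partition
$Y=A\sqcup U_1\sqcup U_2\sqcup U_3$ such that
\begin{enumerate}
\item $5\leq|A|\leq6\eps|Y|$ and $|U_i|\geq\frac3{10}|Y|$;
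\item $g$ carries all rows in $U_i$, and $gU_i\cap U_i=\varnothing$;
\item $g=\sigma r$, where $\sigma\in\Alt(Y)$ and $r$ is a product of two
commutators in $Q(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_0$ consist of the rows not carried by $g$ and of two more rows. The
injection $y\mapsto gy$ extends from $Y\smallsetminus A_0$ to some
$\sigma\in\Alt(Y)$, and $r=\sigma^{-1}g$ lies in $Q(A_0)$. Adding three rows to
$A_0$ we obtain a set $A$, for which (3) holds by Lemma \ref{lem:two}. Moreover
$|A|\leq\eps|Y|+5\leq6\eps|Y|$.

The graph on $Y\smallsetminus A$ with edges $\{y,gy\}$ is a disjoint union of
paths and cycles. Each component has a proper three-colouring in which the
sizes of the colour classes differ by at most one. By permuting the colours on
the components we get such a colouring of the whole graph. Its classes $U_i$
satisfy (2), and $|U_i|\geq(|Y|-|A|-2)/3\geq\frac3{10}|Y|$.
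\end{proof}

\begin{proposition}\label{prop:sixteen}
Let $f,g\in Q(Y)$ be $\eps$-free. Then $f$ is a product of at most sixteen
conjugates of $g^{\pm1}$. It is also a product of three commutators.
\end{proposition}

\begin{proof}
Lemma \ref{lem:decomposition} for $f$ gives a set $A$ and a factorisation
$f=\sigma r$. Every element of a finite alternating group of degree at least
five is a commutator (see \cite{Ore}), which proves the second claim.

Let $U$ be the set $U_1$ which the same lemma gives for $g$. Suppose that
$4j\leq|Y|/4$, and let $\alpha\in\Alt(U)$ be a product of $2j$ disjoint
transpositions. Then $[g,\alpha]$ lies in $\Alt(Y)$ and is a product of $4j$
disjoint transpositions. All permutations of this cycle type are conjugate in
$\Alt(Y)$. Call them \emph{short involutions}, allowing $j=0$. We have seen
that a short involution is a product of two conjugates of $g^{\pm1}$.

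Like every permutation, $\sigma$ is a product of two elements of $\Sym(Y)$ of
order at most two. Each of them consists of $8j+j'\leq|Y|/2$ disjoint
transpositions with $0\leq j'\leq7$. So it is a product of two short
involutions and a permutation moving at most $14$ rows. Moving the two
remainders to the right, we obtain
\[
f=\iota_1\iota_2\iota_3\iota_4\,r',\qquad r'\in Q(A'),\quad|A'|\leq6\eps|Y|+28,
\]
with short involutions $\iota_i$. Since $|A'|+3\leq37\eps|Y|\leq|U|$, Lemma
\ref{lem:two} shows that a conjugate of $r'$ is a product of two commutators in
$Q(U)$. But $g$ displaces $Q(U)$. By Lemma \ref{lem:displace}, $r'$ is a
product of eight conjugates of $g^{\pm1}$.
\end{proof}

\section{Generation by three-cycles}\label{sec:generation}

Here we give a criterion for a subgroup of $P(Y)$ to be the whole group.
Throughout the section $|Y|\geq5$.

A subset $W\subset\Z\times Y$ is \textbf{thin} if it meets each row at most
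once. The group $P(Y)$ is transitive on ordered thin triples. A permutation
$\alpha$ of a thin set has the periodic extension
$\alpha^\sharp=\prod_{n\in\Z}t^n\alpha t^{-n}$. If $\alpha$ is a three-cycle, we
call $\alpha^\sharp$ a \textbf{periodic three-cycle}.

\begin{lemma}\label{lem:generation}
Suppose that $H<P(Y)$ contains $\Alt(W)^\sharp$ for some thin set $W$ with
$|W|\geq5$. If the periodic three-cycles lying in $H$ generate a group which is
transitive on $\Z\times Y$, then $H=P(Y)$.
\end{lemma}

\begin{proof}
Call a thin set $V$ with $|V|\geq3$ \emph{good} if $\Alt(V)^\sharp<H$. Shifts
of good sets are good. By \eqref{eq:alt}, a thin union of two intersecting good
sets is good. We may assume that $W$ is a maximal good set. We first observe:
\begin{itemize}
\item[$(*)$] if $\{x,y,z\}$ is good and $x\in W$, then $\{x,x',y\}$ is good for
some $x'\in W$.
\end{itemize}
To see this, choose distinct $x',x''\in W$ outside the rows of $x$, $y$, and
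$z$. Conjugating $(x\,y\,z)^\sharp$ by $(x\,x'\,x'')^\sharp$ we get
$(x'\,y\,z)^\sharp$. Hence $\{x,x',y,z\}$ is good, and $(*)$ follows.

Suppose that $W$ misses a row. By transitivity there is a good triple
$\{x,y,z\}$ such that $W$ meets the row of $x$ and misses the row of $y$. After
a shift $x\in W$. By $(*)$ the set $W\cup\{y\}$ is good, contrary to
maximality. So $W$ meets every row. Conjugating $H$ by an element of $\Z^Y$, we
may assume that $W=\{0\}\times Y$, that is, $\Alt(Y)<H$.

The integers $j$ with $j\Z_0^Y\subseteq H$ form a subgroup $d\Z$. Consider a
good triple $\{x,y,z\}$ with $x$ in column $0$ and $y$ in column $j$. The
element $(x\,x'\,y)^\sharp$ provided by $(*)$ differs from an element of
$\Alt(Y)$ by a translation of one row by $j$ and of another row by $-j$. The
$\Alt(Y)$-conjugates of this translation generate $j\Z_0^Y$, so $j\in d\Z$.
Thus all periodic three-cycles in $H$ preserve $d\Z\times Y$. Transitivity
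forces $d\Z=\Z$.
\end{proof}

\begin{corollary}\label{cor:generation}\
\begin{enumerate}
\item $P(Y)$ is generated by periodic three-cycles.
\item $Q(Y)$ is generated by $P(Y)$ and any one three-cycle with thin support.
\item If $|Y|=8$, then $Q(Y)$ is two-generated.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) is a special case of the lemma. The group in (2) contains all
three-cycles with thin support, and they generate $\Alt(\Z\times Y)$ by
\eqref{eq:alt}.

For (3) let $Y=\{1,\dots,8\}$. Take $\alpha=(1\,2\,3\,4\,5)$ and
$\beta=(1\,2\,3)$ in $\Alt(Y)$, and
\[
\gamma=\big((0,4)\ (1,5)\ (0,6)\ (0,7)\ (0,8)\big)^\sharp,\qquad
c=\big((0,6)\ (0,7)\ (0,8)\big).
\]
In each of the products $\alpha c$ and $\beta\gamma$ the factors commute and
have coprime orders. So $\langle\alpha c,\beta\gamma\rangle$ contains all four
elements. Now $\langle\alpha,\beta\rangle=\Alt(\{1,\dots,5\})$. Conjugating by
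powers of $\gamma$, we find $((0,1)\ (0,2)\ x)^\sharp$ in
$\langle\alpha,\beta,\gamma\rangle$ for $x=(1,5)$, $(0,6)$, $(0,7)$, and
$(0,8)$. By the lemma $\langle\alpha,\beta,\gamma\rangle=P(Y)$, and (2)
applies.
\end{proof}

\section{Enlarging the supports}\label{sec:enlarge}

Let $F$ be the free group of rank two. This section is occupied by the proof of
the following statement.

\begin{theorem}\label{thm:enlarge}
Let $\rho\colon F\to Q(Y)$ be an epimorphism, where $|Y|\geq5$. For every
finite $W\subset F$ and every $\eps$ there are a finite set $Y'$ with
$|Y'|\geq1/\eps$ and an epimorphism $\rho'\colon F\to Q(Y')$ such that, for
$w\in W$,
\begin{itemize}
\item if $\rho(w)=1$, then $\rho'(w)=1$;
\item if $\rho(w)\neq1$, then $\rho'(w)$ is $\eps$-free.
\end{itemize}
\end{theorem}

It is convenient to replace $F$ by the free product
\[
\Lambda=P(Y)*\langle c\mid c^3\rangle,\qquad Y=\{1,\dots,|Y|\}.
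\]
By Corollary \ref{cor:generation}(1), $\Lambda$ is generated by elements of
order three. We measure length in $\Lambda$ with respect to the finite
symmetric generating set which consists of $c^{\pm1}$, the elements of
$\Alt(Y)$, and the translations of one row by $1$ and of another by $-1$. Given
an action of $\Lambda$, the \textbf{trajectory} of a point under $w\in\Lambda$
is the sequence of points obtained by applying, one by one, the letters of a
fixed shortest word for $w$.

For $D\subseteq\Z$ let $\pi_D$ be the action of $\Lambda$ on $\Z\times Y$ in
which $P(Y)$ acts as before, while $c$ acts as $(1\,2\,3)$ on each column
$n\in D$ and trivially on the other columns. Each generator changes the column
of a point by at most one. Put $\pi=\pi_{\{0\}}$. This is an epimorphism onto
$Q(Y)$, and $\pi_\varnothing$ is its composition with $Q(Y)\to P(Y)$.

\begin{lemma}\label{lem:sparse}
Let $w\in\Lambda$ have length at most $R$. If $D$ is nonempty and its distinct
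elements differ by at least $2R+2$, then $\pi_D(w)=1$ if and only if
$\pi(w)=1$.
\end{lemma}

\begin{proof}
A trajectory starting in column $n$ stays in the columns $[n-R,n+R]$, and at
most one of these belongs to $D$. If $d$ does, then $\pi_D(w)$ agrees on column
$n$ with $t^d\pi(w)t^{-d}$. If none does, which happens for some $n$, then it
agrees there with the periodic permutation $\pi_\varnothing(w)$. So
$\pi_D(w)=1$ exactly when $\pi_\varnothing(w)=1$ and $\pi(w)$ fixes the columns
$[-R,R]$ pointwise. This condition does not depend on $D$, and we may take
$D=\{0\}$.
\end{proof}

Longer words are able to see the distances between the elements of $D$. For
$a\geq1$ choose $u_a\in P(Y)$ which sends $(0,1)$, $(0,2)$, $(0,3)$ to
$(-a,3)$, $(-a,4)$, $(-a,5)$ respectively, and put
\begin{equation}\label{eq:marker}
m_a=[c,{}^{u_a}c].
\end{equation}
Then $\pi_D(m_a)$ acts as the three-cycle $[(1\,2\,3),(3\,4\,5)]$ on each
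column from $D\cap(D-a)$, and trivially elsewhere. In particular $\pi(m_a)=1$.

The next lemma provides a finite action in which short elements have large
supports, and which nevertheless contains a long piece of the action
$\pi_\varnothing$.

\begin{lemma}\label{lem:block}
Let $L\geq1$ be an integer and $\theta>0$. There are arbitrarily large finite
transitive $\Lambda$-sets $B$ with the following properties.
\begin{enumerate}
\item Let $w$ have length at most $L$. If $\pi(w)=1$, then $w$ acts trivially
on $B$. Otherwise $w$ fixes at most $\theta|B|$ points.
\item There are $q\geq2L+2$ and a $P(Y)$-equivariant injection
$\Delta\colon(\Z/q)\times Y\to B$ such that $c$ fixes $\Delta(n,y)$ whenever
$|n|\leq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\geq2L+2$ the action $\pi_D$ with $D=L+1+i\Z$ descends to the finite set
$B_i=(\Z/i)\times Y$. The image of $\Lambda$ in $\Sym(B_i)$ contains all
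three-cycles on points from three different rows, and it is generated by
elements of order three. So it equals $\Alt(B_i)$. These groups are simple,
nonabelian, and pairwise nonisomorphic. Hence $\Lambda$ maps onto the product
of any finite number of them, and it is transitive on
\[
B=\prod_{i=2L+2}^JB_i.
\]
An element $w$ of length at most $L$ moves points of $\Z\times Y$ by fewer than
$i$ columns. By Lemma \ref{lem:sparse}, it is trivial on $B_i$ if and only if
$\pi(w)=1$. If $\pi(w)\neq1$, the proportion of its fixed points in $B$ is
therefore at most
\[
\prod_{i=2L+2}^J\Big(1-\frac1{i|Y|}\Big),
\]
which tends to zero as $J\to\infty$. This gives (1). For (2), let $q$ be the
least common multiple of $2L+2,\dots,J$, and let $\Delta$ be the diagonal map.
If $|n|\leq L$, then $n\not\equiv L+1$ modulo any $i\geq2L+2$, so $c$ fixes
$\Delta(n,y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:enlarge}]
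It suffices to find, for a given $R$, an epimorphism
$\pi'\colon\Lambda\to Q(Y')$ with $|Y'|\geq1/\eps$ such that, for all $w$ of
length at most $R$, the element $\pi'(w)$ is trivial if $\pi(w)=1$ and
$\eps$-free otherwise. Indeed, write $\rho=\pi\tilde\rho$ with
$\tilde\rho\colon F\to\Lambda$. For each generator $s$ of $\Lambda$ choose
$w_s\in F$ with $\rho(w_s)=\pi(s)$. Let $R$ bound the lengths of the elements
$s^{-1}\tilde\rho(w_s)$ and of the elements of $\tilde\rho(W)$. Then
$\rho'=\pi'\tilde\rho$ is onto and has the required properties.

\emph{The action.} Put $a=2R+2$, and choose $L\geq a$ which bounds the lengths
of $m_a$ and $m_{3a}$. Take $B$, $q$, and $\Delta$ from Lemma \ref{lem:block},
with $\theta=\eps/2$. Let $B^\circ$ be the complement of the image of $\Delta$.
It is $P(Y)$-invariant. Put $p=q+2L+3a+1$ and
\[
X=(\Z\times Y)\sqcup(\Z\times B^\circ),\qquad
t'(n,y)=(n+p,y),\quad t'(k,b)=(k+1,b).
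\]
By means of $\Delta$ we identify
\[
C=([0,q-1]\times Y)\sqcup(\{0\}\times B^\circ)
\]
with $B$. The translates of $C$ by the powers of $t'$ are called \emph{cells},
and those of $[q,p-1]\times Y$ are called \emph{gaps}. Cells and gaps partition
$X$. Let $Y'=C\cup([q,p-1]\times Y)$, and identify $X$ with $\Z\times Y'$ so
that $Y'$ becomes column zero and $t'$ becomes the shift. In this proof the
word ``column'' will nevertheless refer to $\Z\times Y$. Finally, put $d=q+L$
and
\[
D=(\{d,d+a\}+p\Z)\cup\{d+3a\}.
\]
The columns from $D$ lie in the gaps. Distinct elements of $D$ differ by at
least $a$, and those in different gaps differ by more than $3a$.

Let $P(Y)$ act on $\Z\times Y$ as before, and on $\Z\times B^\circ$ through the
second coordinate. Let $c$ act on each cell as it does on $B$, and on the gaps
as $\pi_D(c)$. This defines an action $\pi'$ of $\Lambda$ on $X$. The group
$P(Y)$ commutes with $t'$. The permutation $\pi'(c)$ is the product of the
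three-cycle in column $d+3a$ and of a permutation $\bar c$ of order three which
commutes with $t'$. As $P(Y)$ is generated by elements of order three, we get
\[
H:=\langle\pi'(P(Y)),\bar c\rangle<P(Y')\qquad\text{and}\qquad
\pi'(\Lambda)<Q(Y').
\]

\emph{Short elements.} A \emph{border} is a place in $\Z\times Y$ where a
column of a cell is adjacent to a column of a gap. Its \emph{collar} consists
of the $L$ nearest columns on either side. By Lemma \ref{lem:block}(2) and the
choice of $D$, both $\pi'(c)$ and $\pi_D(c)$ fix all collars pointwise. Consider
the $\pi'$-trajectory of a point under an element $w$ of length at most $L$.
\begin{itemize}
\item Suppose it crosses a border. Following it forwards and backwards from the
crossing, we see that it lies entirely in the collar. So it is also a
trajectory for $\pi_\varnothing$ and for $\pi_D$.
\item Suppose it crosses no border. Then either it stays in one cell and is a
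trajectory in $B$, or it stays in one gap and is a trajectory for $\pi_D$.
\end{itemize}

Assume that $\pi(w)=1$. Then $\pi_\varnothing(w)=1$ and $w$ is trivial on $B$.
Hence $\pi'(w)$ is trivial on the cells and agrees with $\pi_D(w)$ on the gaps.
If the length of $w$ is at most $R$, Lemma \ref{lem:sparse} gives $\pi'(w)=1$.
Next take $w=m_a$ and $w=m_{3a}$. Since
\[
D\cap(D-a)=d+p\Z\qquad\text{and}\qquad D\cap(D-3a)=\{d\},
\]
the element $\pi'(m_{3a})$ is a single three-cycle in column $d$, and
$\pi'(m_a)$ is its $t'$-periodic extension.

Now assume that $\pi(w)\neq1$. On the points of each cell which lie outside the
collars, $\pi'(w)$ acts as $w$ does on $B$. So it carries at least
$(1-\eps/2)|B|-2L|Y|$ rows of $\Z\times Y'$, while
$|Y'|=|B|+(2L+3a+1)|Y|$. The numbers $L$ and $a$ were fixed before $B$. Taking
$B$ large, we make $|Y'|\geq1/\eps$ and all such elements $\pi'(w)$
$\eps$-free.

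\emph{Surjectivity.} The three-cycle by which $\pi'(c)$ differs from $\bar c$
is a $P(Y)$-conjugate of $\pi'(m_{3a})$. Thus $H<\pi'(\Lambda)$, and by
Corollary \ref{cor:generation}(2) it remains to prove that $H=P(Y')$.

The group $H$ is the image of $\pi'(\Lambda)$ under $Q(Y')\to P(Y')$, so it
contains the periodic element $\pi'(m_a)$. Conjugating by $P(Y)$, we find in
$H$ the $t'$-periodic extension of every three-cycle on points from three
different rows of $\Z\times Y$. Hence any column can serve as the set $W$ in
Lemma \ref{lem:generation}. Moreover, the normal subgroup of $H$ generated by
its $t'$-periodic three-cycles has an orbit $O$ containing $\Z\times Y$.

The group $H$ permutes the orbits of this normal subgroup. It preserves $O$,
because $P(Y)$ preserves $\Z\times Y$ and $\bar c$ fixes a point there. On the
other hand, every point $(k,b)\in\Z\times B^\circ$ can be moved into
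$\Z\times Y$ by $H$. For this, use transitivity to find a trajectory in $B$ from
$b$ to the image of $\Delta$, and follow it in the cell of $(k,b)$ until it
first leaves $B^\circ$. Therefore $O=X$, and Lemma \ref{lem:generation} gives
$H=P(Y')$.
\end{proof}

\section{Displacement and characters}\label{sec:characters}

Our aim now is to show that a character of $Q(Y)$ takes almost the same value
on all $\eps$-free elements.

Extend a character $\tau$ linearly to the complex group algebra, and put
$\|x\|_2=\tau(x^*x)^{1/2}$. This seminorm is invariant under multiplication by
group elements on either side, and $|\tau(xy)|\leq\|x\|_2\|y\|_2$. For
$U\subseteq Y$ let $e_U$ be the average of the elements of $\Alt(U)<\Alt(Y)$.
It is a projection in the finite-dimensional $C^*$-algebra $\mathbf C\Alt(Y)$.
By counting dimensions, any two projections in this algebra satisfy
\begin{equation}\label{eq:modular}
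\tau(p\vee q)+\tau(p\wedge q)=\tau(p)+\tau(q).
\end{equation}
Under the assumptions of \eqref{eq:alt} we have $e_U\wedge e_V=e_{U\cup V}$.

\begin{lemma}\label{lem:superadditive}
Let $A\subset V\subseteq Y$, and let $k$ be a positive integer with
$k|A|\leq|V|-3$. Then $\tau(e_{V\smallsetminus A})-\tau(e_V)\leq1/k$.
\end{lemma}

\begin{proof}
For fixed $V$ the left hand side depends only on $|A|$. Denote it by
$\psi(|A|)$. If $A_1,A_2\subset V$ are disjoint and $|A_1|+|A_2|\leq|V|-3$,
then
\[
e_{V\smallsetminus A_1}\wedge e_{V\smallsetminus A_2}=e_V,\qquad
e_{V\smallsetminus A_1}\vee e_{V\smallsetminus A_2}
\leq e_{V\smallsetminus(A_1\cup A_2)}.
\]
By \eqref{eq:modular}, $\psi(|A_1|)+\psi(|A_2|)\leq\psi(|A_1|+|A_2|)$. Hence
$k\psi(|A|)\leq\psi(k|A|)\leq1$.
\end{proof}

\begin{proposition}\label{prop:characters}
There is an absolute constant $M$ such that
$|\tau(g)-\tau(e_Y)|\leq M\sqrt\eps$ for every character $\tau$ of $Q(Y)$ and
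every $\eps$-free $g\in Q(Y)$.
\end{proposition}

\begin{proof}
Take $A$, $U_i$, and $g=\sigma r$ from Lemma \ref{lem:decomposition}. The
projections $e_{U_i}$ commute, and their product $p$ satisfies $p\geq e_Y$. We
show in turn that
\[
\tau(p)-\tau(e_Y)=O(\eps),\qquad \tau(gp)-\tau(p)=O(\sqrt\eps),\qquad
\tau(g)-\tau(gp)=O(\eps),
\]
with absolute implied constants.

We have $p=\bigwedge_ie_{U_i}$ and $e_Y=\bigwedge_ie_{U_i\cup A}$. If one term
of a meet is replaced by a smaller projection, then by \eqref{eq:modular} the
value of $\tau$ on the meet drops by no more than its value on that term. Lemma
\ref{lem:superadditive} with $k=\lfloor|U_i|/|A|\rfloor\geq1/(40\eps)$ now
gives
\[
\|p-e_Y\|_2^2=\tau(p)-\tau(e_Y)
\leq\sum_{i=1}^3\big(\tau(e_{U_i})-\tau(e_{U_i\cup A})\big)\leq120\eps.
\]

For the second estimate put $\nu(h)=\|(h-1)p\|_2$, where $h\in Q(Y)$. This
function is subadditive. It is invariant under conjugation by $Q(A)$, since
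this subgroup commutes with $p$. If $h\in\Alt(Y)$, then $(h-1)e_Y=0$, so
$\nu(h)\leq2\|p-e_Y\|_2$. Choose $h\in\Alt(Y)$ with $hA\cap A=\varnothing$. It
displaces $Q(A)$. By Lemma \ref{lem:displace}, $r$ is a product of eight
conjugates of $h^{\pm1}$ by elements of $Q(A)$. Hence
\[
|\tau(gp)-\tau(p)|\leq\nu(g)\leq\nu(\sigma)+\nu(r)\leq18\|p-e_Y\|_2.
\]

For the third estimate write $1-p=z_1+z_2+z_3$, where
$z_i=(1-e_{U_i})\prod_{j<i}e_{U_j}$. Fix $i$, and put $H=\Alt(U_i)$,
$e=e_{U_i}$, and $x=|H|^{-1}\sum_{h\in H}{}^hg$. The elements $x$, $e$, and
$z_i$ commute with $H$. Thus
\[
|\tau(gz_i)|=|\tau(xz_i)|=|\tau(x(1-e)z_i)|\leq\|x(1-e)\|_2
\]
and
\[
\|x(1-e)\|_2^2=\tau\big(g^{-1}x(1-e)\big)
=\frac1{|H|}\sum_{h\in H}\tau\big(g^{-1}hg\cdot h^{-1}(1-e)\big).
\]
The groups $g^{-1}Hg$ and $H$ have disjoint supports. On their direct product
$\tau$ is a convex combination of products $\chi\otimes\chi'$ of normalised
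irreducible characters of $H$. Evaluate the last expression on such a product.
If $\chi'$ is trivial, we get zero because of the factor $1-e$. Otherwise the
orthogonality relations give $0$ or $n^{-2}$, where $n$ is the dimension of the
representation affording $\chi'$. Since $|U_i|\geq6$, we have $n\geq|U_i|-1$.
So $|\tau(gz_i)|\leq1/(|U_i|-1)=O(\eps)$.
\end{proof}

\section{Ideals of group algebras}\label{sec:ideals}

In this section we isolate a condition which, for a simple group, leaves no
room for ideals. Let $E$ be a finite subset of a group $\Gamma$, with $1\in E$.
We say that $E$ \textbf{separates cycles} if, for each $\ell\in\{3,5\}$, there
are a subgroup of $\Gamma$ identified with $\Alt(n)$, where $n\geq25|E|$, and
an element $\sigma$, such that the conjugates ${}^g\sigma$, $g\in E$, are
$\ell$-cycles in $\Alt(n)$ with pairwise disjoint supports.

\begin{lemma}\label{lem:separates}
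For each $k$ there is $\eps$ with the following property. If $|Y|\geq1/\eps$,
$1\in E\subset Q(Y)$, $|E|\leq k$, and all nontrivial elements of $E^{-1}E$ are
$\eps$-free, then $E$ separates cycles.
\end{lemma}

\begin{proof}
At least $(1-k^2\eps)|Y|$ rows are carried by all nontrivial elements of
$E^{-1}E$. For such a row $y$ the rows $gy$, $g\in E$, are distinct, and there
are at most $k^2$ such rows $y'$ with $Ey\cap Ey'\neq\varnothing$. So, for
small $\eps$, we can choose $y_1,\dots,y_\ell$ among them with pairwise
disjoint sets $Ey_i$, and we have $|Y|\geq25k$. Take the subgroup $\Alt(Y)$ and
$\sigma=(y_1\,\dots\,y_\ell)$. Then ${}^g\sigma=(gy_1\,\dots\,gy_\ell)$.
\end{proof}

\begin{proposition}\label{prop:ideals}
Let $\Gamma$ be a simple group in which every finite set containing $1$
separates cycles. Then, for any field $K$, each nonzero two-sided ideal of
$K\Gamma$ contains the augmentation ideal. If\/ $\Gamma$ is amenable, the same
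holds for closed two-sided ideals of $C^*(\Gamma)$.
\end{proposition}

\begin{proof}
An ideal $I$ of $K\Gamma$ is the intersection of $K\Gamma$ with
$\bar K\otimes_KI$. So we may assume that $K$ is algebraically closed. Choose
$\ell\in\{3,5\}$ different from its characteristic. Let $V$ be a
$K\Gamma$-module on which $\Gamma$ acts nontrivially, hence faithfully, and let
$E\ni1$ be finite. We claim that there is an idempotent $p\in K\Gamma$ with
\begin{equation}\label{eq:idempotent}
pV\neq0\qquad\text{and}\qquad pgp=0\quad\text{for all }g\in E\smallsetminus\{1\}.
\end{equation}

Complete the cycles ${}^g\sigma$ to a family of $5|E|$ disjoint $\ell$-cycles
in $\Alt(n)$. The module $V$ is the sum of their joint eigenspaces. By
faithfulness, on some nonzero joint eigenspace the eigenvalues of the cycles are
not all equal. One root of unity $\zeta$ occurs there at least $|E|$ times, and
some $\xi\neq\zeta$ occurs too. Every even permutation of our family of cycles
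is induced by a conjugation in $\Alt(n)$, and $5|E|\geq|E|+2$. Hence there is a
nonzero vector on which $\sigma$ acts by $\xi$ and each ${}^g\sigma$,
$g\in E\smallsetminus\{1\}$, acts by $\zeta$. For $h$ of order $\ell$ and an
$\ell$-th root of unity $\eta$, let
$p_\eta(h)=\ell^{-1}\sum_{j=0}^{\ell-1}\eta^{-j}h^j$. Put
\[
p=p_\xi(\sigma)\prod_{g\in E\smallsetminus\{1\}}p_\zeta({}^g\sigma).
\]
The factors are commuting idempotents, and $pV\neq0$. For
$g\in E\smallsetminus\{1\}$, the element $p$ has the factor
$p_\zeta({}^g\sigma)$, while $gpg^{-1}$ has the factor $p_\xi({}^g\sigma)$. So
$p\cdot gpg^{-1}=0$, which proves the claim.

A nonzero ideal $I$ contains an element $x$ whose coefficient at the identity
is $1$. Let $E$ be the support of $x$, and $V=K\Gamma/I$. If $\Gamma$ acted
nontrivially on $V$, then \eqref{eq:idempotent} would give $p=pxp\in I$, which
contradicts $pV\neq0$. Thus $g-1\in I$ for all $g\in\Gamma$.

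A proper closed ideal of $C^*(\Gamma)$ is the kernel of a unitary
representation $V$. Assume that $\Gamma$ acts nontrivially on $V$. For
$K=\mathbf C$ the idempotent $p$ is self-adjoint, so a unit vector $v\in pV$
satisfies $\langle gv,v\rangle=\delta_1(g)$ for all $g\in E$. As $E$ is
arbitrary, $V$ weakly contains the regular representation. For amenable
$\Gamma$ the latter is faithful on $C^*(\Gamma)$, and the ideal is zero.
\end{proof}

\section{Generic limits}\label{sec:limit}

We now put the pieces together. The normal subgroups $N$ of $F$ form a compact
metrisable subspace of $\{0,1\}^F$, whose points we regard as \textbf{marked
groups} $F/N$. A condition is open if, whenever it holds, it is guaranteed by
finitely many equalities and inequalities between words. Let $\mathcal Q$ be
the set of kernels of epimorphisms $F\to Q(Y)$, for all finite $Y$ with
$|Y|\geq5$. It is nonempty by Corollary \ref{cor:generation}(3). Let
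$\mathcal X$ be its closure.

\begin{proof}[Proof of Theorems \ref{thm:main}, \ref{thm:ideals}, and
\ref{thm:characters}]
Consider the following countably many conditions on $\Gamma=F/N$, where
$N\in\mathcal X$. They are indexed by integers $j\geq1$, elements $f,g\in F$,
and finite sets $E\subset F$ containing $1$.
\begin{enumerate}
\item There is a finite nonempty $S\subset\Gamma$ with
$|sS\smallsetminus S|<|S|/j$ for both generators $s$.
\item One of $f$, $g$ is trivial in $\Gamma$, or else $f$ is both a product of
at most sixteen conjugates of $g^{\pm1}$ and a product of three commutators in
$\Gamma$.
\item One of $f$, $g$ is trivial in $\Gamma$, or else $|\tau(f)-\tau(g)|<1/j$
for all characters $\tau$ of $\Gamma$.
\item The image of $E$ in $\Gamma$ separates cycles.
\end{enumerate}

Conditions (1), (2), and (4) are open by the remark above. To see that (3) is
open, let $N_k\to N$ and suppose that it fails for each $N_k$. Then
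$f,g\notin N$, and there are characters $\tau_k$ of $F$, equal to $1$ on $N_k$,
with $|\tau_k(f)-\tau_k(g)|\geq1/j$. A pointwise limit of a subsequence is a
character which equals $1$ on $N$. It descends to $F/N$, so (3) fails for $N$.

Condition (1) holds on all of $\mathcal Q$, as the groups $Q(Y)$ are amenable.
By Theorem \ref{thm:enlarge}, for any $\eps$, each nonempty open subset of
$\mathcal X$ contains a marked group $Q(Y')$ with $|Y'|\geq1/\eps$ in which
$f$, $g$, and all elements of $E^{-1}E$ are trivial or $\eps$-free. For small
$\eps$ this group satisfies (2), (3), and (4), by Propositions
\ref{prop:sixteen} and \ref{prop:characters} and Lemma \ref{lem:separates}.
Thus every condition is dense. By the Baire category theorem, all of them hold
on a dense $G_\delta$ subset $\mathcal G\subseteq\mathcal X$.

Let $\Gamma$ be a group from $\mathcal G$. It is amenable by (1) and infinite
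by (4). By (2) it is sixteen-uniformly simple and has commutator width at most
three. An isolated point of $\mathcal X$ would lie in both $\mathcal Q$ and
$\mathcal G$, which is impossible since $Q(Y)$ is not simple. So $\mathcal G$
has the cardinality of the continuum. A finitely generated group has only
countably many markings, and Theorem \ref{thm:main} follows.

Theorem \ref{thm:ideals} follows from (4) and Proposition \ref{prop:ideals},
because the augmentation ideal has codimension one.

By (3), a character of $\Gamma$ takes a constant value $\lambda$ on
$\Gamma\smallsetminus\{1\}$. Positive definiteness on arbitrarily large finite
sets gives $0\leq\lambda\leq1$. This is the first claim of Theorem
\ref{thm:characters}. The second is a standard consequence (cf.\
\cite{DM,PT}), whose proof we recall. For a measure preserving action on
$(\Omega,\mu)$, let $\Gamma$ act on $L^2$ of the orbit equivalence relation
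through the first coordinate. The matrix coefficient of the indicator of the
diagonal is the character $g\mapsto\mu(\operatorname{Fix}g)$. If the action is
not essentially free, then $\lambda>0$, so this representation has a nonzero
invariant vector. Then the finite orbits have positive measure. For an infinite
simple group they are fixed points, and an ergodic action must be trivial.
\end{proof}

We do not claim that the constant sixteen is optimal. Also, our groups contain
all finite groups, and the arguments depend on this torsion.

\begin{question}
What is the least $N$ for which an infinite finitely generated amenable group
can be $N$-uniformly simple? Can such a group be torsion-free, for some $N$?
\end{question}

\end{document}
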